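\documentclass[12pt,envcountsect,runningheads]{llncs}
\usepackage{fullpage}
\usepackage{amssymb,amsmath}

\newcommand{\F}{\mathcal{F}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Planar}{\mathsf{Planar}}

\title{A Kuratowski Theorem for Sublogarithmic Stochastic Planarization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
Every $n$-vertex graph embeds into a random planar graph with distortion $O(\log n)$, while for graphs of bounded genus constant distortion suffices.

We determine exactly which minor-closed families can be planarized with distortion $o(\log n)$. There are three obstructions, obtained from $K_5$ and $K_{3,3}$ by recursive edge replacement. A family that contains one of them requires distortion $\Theta(\log n)$. Every other family admits distortion $O(\log^{2/3} n)$, and the embedding can be sampled in polynomial time. The same gap holds when planar graphs are replaced by any proper minor-closed family that is closed under $1$-sums. We also show that the exponent $2/3$ cannot be lowered below $1/2$.
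\end{abstract}

\section{Introduction}

A stochastic planarization of a graph is a random planar graph in which no distance shrinks, and every distance grows only a little in expectation (see Section~\ref{sec:prelims}). It allows algorithms for planar graphs to be applied to graphs that are not planar. Graphs of genus $g$ can be planarized with distortion $O(\log(g+1))$ \cite{Sid10}, and Makarychev and Sidiropoulos \cite{MS12} showed that no drawing is needed to do this efficiently.

It is natural to ask how far the method extends. Distortion $O(\log n)$ is always possible, even with trees in place of planar graphs \cite{FRT04}. Planarization is therefore useful only for families on which it beats this bound. Some families, such as the graphs of large constant treewidth, are known to require distortion $\Omega(\log n)$ \cite{CG04,CJLV08}. These lower bounds are proved by repeatedly replacing the edges of a fixed graph with copies of itself.

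We show that, for minor-closed families, this construction is the only source of logarithmic lower bounds. A \emph{gadget} is a simple graph $J$ with two non-adjacent \emph{terminals} $s,t$, such that $J+st$ is $2$-connected. The $0$-th \emph{power} of $J$ is a single edge. A $(k+1)$-st power is obtained from $J$ by replacing every edge with a $k$-th power, whose terminals are identified with the ends of the edge in either order. We say that $J$ is \emph{recurrent} in a family $\F$ if $\F$ contains a $k$-th power of $J$ for every $k$. The three \emph{Kuratowski gadgets} are:
\begin{itemize}
\item $K_5$ minus an edge, whose ends are the terminals;
\item $K_{3,3}$ minus an edge, whose ends are the terminals;
\item $K_{3,3}$, with two vertices on the same side as the terminals.
\end{itemize}
Let $D_n(\F,\CC)$ be the least distortion with which all graphs in $\F$ on at most $n$ vertices, with arbitrary edge lengths, embed stochastically into a family $\CC$.

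\begin{theorem}[Main result]\label{thm:planar}
Let $\F$ be a minor-closed family. If one of the three Kuratowski gadgets is recurrent in $\F$, then $D_n(\F,\Planar)=\Theta(\log n)$. Otherwise $D_n(\F,\Planar)=O(\log^{2/3}n)$, and the embedding can be sampled in expected polynomial time, given only the graph and its edge lengths.
\end{theorem}

The proof uses no topology, and it settles the same question for other host families. A \emph{target} is a minor-closed family that contains $K_2$, does not contain all graphs, and contains a graph whenever it contains all of its blocks. Examples are planar graphs, graphs of treewidth at most $k$, and $K_h$-minor-free graphs.

\begin{theorem}[Arbitrary targets]\label{thm:general}
Let $\F$ be a minor-closed family, and let $\CC$ be a target. If some gadget $J\notin\CC$ is recurrent in $\F$, then $D_n(\F,\CC)=\Theta(\log n)$. Otherwise $D_n(\F,\CC)=O(\log^{2/3}n)$, and the embedding can be sampled in expected polynomial time.
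\end{theorem}

One might expect the distortion to be bounded in the second case, as it is for bounded genus. This turns out to be false.

\begin{theorem}[Intermediate growth]\label{thm:middle}
Let $\F^*$ be the family of graphs that have as a minor neither $K_5$ nor the graph obtained by subdividing every edge of $K_{3,3}$ once. Then
\[
\Omega(\sqrt{\log n})\leq D_n(\F^*,\Planar)\leq O(\log^{2/3}n).
\]
\end{theorem}

Thus the best exponent in Theorem~\ref{thm:planar} lies between $1/2$ and $2/3$. We do not determine it, and we do not characterize the families of bounded distortion.

\subsection{Applications}

As in \cite{Bar96,Sid10,MS12}, the embedding yields a reduction for \emph{linear minimization problems}. In such a problem the feasible solutions do not depend on the metric, and the cost of each one is a non-negative combination of distances between given vertices. Solving the problem in the random host gives the following.

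\begin{corollary}
Let $\F$ be a minor-closed family in which no Kuratowski gadget is recurrent. If a linear minimization problem has a polynomial-time $\alpha$-approximation on planar graphs, then it has a randomized $O(\alpha\log^{2/3}n)$-approximation on $\F$, running in expected polynomial time.
\end{corollary}

For example, this applies to the graphs that exclude as minors any fixed subdivision of $K_5$ and any fixed subdivision of $K_{3,3}$. Such graphs can have unbounded genus and unbounded treewidth, even within a single block. Theorem~\ref{thm:general} gives the corresponding reduction for every other target.

\subsection{Overview of the Algorithm}

We give every $2$-connected graph a \emph{rank}, which measures how deeply excluded minors of the target are nested inside it. If no gadget outside the target is recurrent, then ranks are bounded. The rank of the block around a fixed edge therefore changes at only $O(1)$ distance scales.

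We divide the scales into windows of $L$ consecutive scales, and embed each window separately. In a given window, call an edge red if its rank does not change there, and blue otherwise. We first coarsen the graph to the bottom scale of the window. We do this so that every remaining edge owns a private region of the input that witnesses its rank. An excluded minor made of red edges would then raise the rank of one of them. Hence every minor that keeps only red edges belongs to the target.

It remains to delete or contract all the blue edges. Deleting a short edge may force a long detour, and contracting it distorts the red edges nearby. We choose the contractions so that, at every scale, the vertices that move are sparse. We then repair the distances around them, in such a way that a red edge pays $O(1)$ over the entire window. A blue edge pays $O(L^2)$. The total distortion is $O(\log n/L+L^2)$, and we take $L\approx\log^{1/3}n$.

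\subsection{Related Work}

Stochastic embeddings were defined by Bartal \cite{Bar96}. Indyk and Sidiropoulos \cite{IS07} gave the first planarization of graphs of bounded genus, which was improved in \cite{BLS10,Sid10,MS12}. Constant distortion, even into trees, is known for $k$-outerplanar graphs \cite{CGNRS06} and for graphs of bounded pathwidth \cite{LS13}. If the host family may grow with $n$, then minor-free graphs embed with distortion $1+\varepsilon$ into graphs of treewidth $O(\varepsilon^{-1}\log n)$ \cite{Le26}. Our targets are fixed.

Logarithmic lower bounds by edge replacement were proved for trees by Gupta, Newman, Rabinovich and Sinclair \cite{GNRS04} (see also \cite{ST23}), and for other targets by Carroll and Goel \cite{CG04}. The closest earlier result is that of Chakrabarti, Jaffe, Lee and Vincent \cite{CJLV08}. They showed that a family closed under $2$-sums embeds into a minor-closed family with bounded distortion only if it is contained in it. The logarithmic lower bounds in our theorems follow the method of these papers. The new parts are the converse, and the example in Theorem~\ref{thm:middle}.

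We borrow several other ideas. Lee and Sidiropoulos \cite{LS13} use a bounded rank, of a different kind, to limit how often an edge is stretched. Attaching copies of a graph around random neighborhoods is the idea behind their Peeling Lemma \cite{LS09}. Our coarsening uses the exponential shifts of Miller, Peng and Xu \cite{MPX13}, and our choice of contractions resembles the greedy spanner \cite{ADDJS93}. The way we place terminals on a minor is familiar from Seymour's work on matroid minors through a given element \cite{Sey77}.

\subsection{Preliminaries}\label{sec:prelims}

Graphs are finite, and every edge $e$ has a positive length $\ell(e)$; edges of length zero can be contracted beforehand. The shortest-path distance in $G$ is $d_G$, and the diameter of a vertex set is measured in $d_G$. Implicit constants may depend on $\F$ and $\CC$. Running times assume unit-cost arithmetic and sampling of real numbers.

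\paragraph{Minors}
A \emph{block} is a maximal $2$-connected subgraph, or a bridge. A \emph{model} of a graph $W$ consists of disjoint connected branch sets, one for each vertex of $W$, and of a \emph{model edge} between the corresponding branch sets for each edge of $W$. A graph with two terminals is a \emph{rooted minor} of $(Z,x,y)$ if it has a model in $Z$ in which $x$ and $y$ lie in the branch sets of different terminals. A minor-closed family has finitely many excluded minors \cite{RS04}, and one can test for a fixed rooted minor in polynomial time \cite{RS95}.

\paragraph{Stochastic embeddings}
A stochastic embedding of $G$ into $\CC$ with distortion $D$ is a random weighted graph $Y\in\CC$, with a map $f:V(G)\to V(Y)$, such that for all $u,v$ we always have $d_Y(f(u),f(v))\geq d_G(u,v)$, and $\E\, d_Y(f(u),f(v))\leq D\cdot d_G(u,v)$. For the second condition it suffices to prove the bound $D\cdot\ell(e)$ for the ends of every edge $e$.

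A \emph{host} for $G$ is a weighted graph whose vertices are labeled by vertices of $G$, in which every edge is at least as long as the distance between the labels of its ends. Moreover, every $v\in V(G)$ has a designated \emph{image} labeled $v$, which we also denote by $v$. A host never shrinks distances.

\paragraph{Decompositions}
We use three known properties of minor-free graphs.

\begin{theorem}\label{thm:tools}
For every $h$ there exists an integer $\tau\geq1$ such that the following hold for every non-empty simple $K_h$-minor-free graph $G$ and every $\Delta>0$.
\begin{description}
\item{(i)} \emph{(Mader \cite{Mad67})} $G$ has a vertex of degree at most $\tau$.
\item{(ii)} \emph{(Klein, Plotkin \& Rao \cite{KPR93})} There is a random partition of $V(G)$ into sets of diameter at most $\Delta$ that separates any $u,v$ with probability at most $\tau d_G(u,v)/\Delta$.
\item{(iii)} \emph{(Sparse covers \cite{AGMW10,CF25})} There is a family of sets of diameter at most $\tau\Delta$ such that every ball of radius $\Delta$ lies in one of them, and every vertex lies in at most $\tau$ of them.
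\end{description}
The partition and the cover can be obtained in expected polynomial time.
\end{theorem}

\section{Ranks of Blocks}\label{sec:rank}

Fix a target $\CC$, and let $\M$ be its set of excluded minors. These graphs are simple and $2$-connected. In this section and the next we assume that
\begin{equation}\label{eq:star}
\text{every $M\in\M$ contains a cycle of length at least $5$, and is not itself a cycle.}
\end{equation}
This holds for planar graphs, and we remove the assumption in Section~\ref{sec:together}.

Let $\J$ be the finite set of gadgets that arise from some $M\in\M$ in one of two ways. Either we choose two vertices as terminals, and delete the edge between them if there is one; or we split a vertex into two non-adjacent terminals, each of which receives at least one of its edges.

For a finite set $\mathcal K$ of gadgets, a \emph{$\mathcal K$-graph of depth $0$} is a single edge. A \emph{$\mathcal K$-graph of depth $k+1$} is obtained from a member of $\mathcal K$ by replacing every edge with a $\mathcal K$-graph of depth $k$.

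\begin{lemma}[Finding a recurrent gadget]\label{lem:ramsey}
Let $\F$ be minor-closed.
\begin{description}
\item{(i)} If $\F$ contains $\mathcal K$-graphs of every depth, then some member of $\mathcal K$ is recurrent in $\F$.
\item{(ii)} If some member of $\J$ is recurrent in $\F$, then so is some gadget outside $\CC$.
\end{description}
\end{lemma}
\begin{proof}
For a $\mathcal K$-graph $X$ and $J\in\mathcal K$, let $a_J(X)$ be the largest $k$ such that a $k$-th power of $J$ is a rooted minor of $X$. Suppose that $X$ arises from $J$ by replacing each edge $f$ with $X_f$, and choose $f$ minimizing $a_J(X_f)$. Then $a_J(X)\geq a_J(X_f)+1$. Since $f$ lies on a path between the terminals of $J$, the graph $X_f$ is a rooted minor of $X$. Hence $a_{J'}(X)\geq a_{J'}(X_f)$ for all $J'$. By induction, $\sum_J a_J(X)$ is at least the depth of $X$, which proves (i).

For (ii), let $J\in\J$ arise from $M$. By \eqref{eq:star}, $J$ contains a cycle. In a second power of $J$, the copy of $J$ on an edge of this cycle forms a $J+st$ minor with the rest of the cycle. As $M$ is a minor of $J+st$, every second power is a gadget outside $\CC$. Now apply (i) to the finite set of second powers of $J$.
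\qed
\end{proof}

Let $\A_{2k}$ be the set of $\J$-graphs of depth $k$, and let $\A_{2k+1}$ consist of the series compositions of two members of $\A_{2k}$. Every member of $\A_{j+1}$ has a rooted minor in $\A_j$. For odd $j$, this uses the fact that the terminals of a gadget are not adjacent.

\begin{definition}[Rank]
Let $Z$ be $2$-connected or a single edge. Its \emph{rank} is the largest $j$ such that $(Z,x,y)$ has a rooted minor in $\A_j$ for all distinct $x,y\in V(Z)$.

For an edge $e$ of $G$ and $\rho>0$, consider the subgraph induced by the vertices within distance $\rho$ of both ends of $e$. We let $\rank(e,\rho)$ be the rank of its block containing $e$, or $0$ if this subgraph does not contain $e$.
\end{definition}

If $Z\subseteq Z'$, then by Menger's theorem any two vertices of $Z'$ can be joined to $Z$ by disjoint paths. So the rank of $Z'$ is at least that of $Z$. In particular, $\rank(e,\rho)$ is non-decreasing in $\rho$.

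\begin{lemma}[Increasing the rank]\label{lem:growth}
Let $W$ be obtained from some $M\in\M$ by replacing every edge with a member of $\A_j$. If a graph contains a model of $W$, then all model edges lie in one block, and this block has rank at least $j+1$.
\end{lemma}
\begin{proof}
Shrink each branch set to a tree whose leaves are ends of model edges. Since $W$ is $2$-connected, the trees and the model edges form a $2$-connected graph $Z$. This proves the first assertion. If $j$ is even, we now replace $M$ by one of its cycles of length at least $5$, and redefine $W$ and $Z$ accordingly. It suffices to bound the rank of $Z$.

Let $x,y\in V(Z)$ be distinct. If they lie in the same tree, delete an edge of that tree which separates them. Then contract all tree edges. The result is either $W$, with $x,y$ as two of its vertices, or $W$ with one vertex split into $x$ and $y$, each having at least one edge.

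Call the graphs that replace the edges of $M$ \emph{pieces}. A piece remains connected when one of its terminals is removed. For even $j$ we must find two intact pieces in series between $x$ and $y$. For odd $j$ every piece consists of two \emph{halves} from $\A_{j-1}$, and we must find a member of $\J$, rooted at $x,y$, with an intact half on each edge.

\emph{Case 1: $x$ and $y$ are two vertices of one piece, or the two copies of an inner vertex of a piece.} Let $p,q$ be the terminals of this piece. By Menger's theorem, two disjoint paths in the piece join $\{x,y\}$ to $\{p,q\}$. Contract them and delete the rest of the piece. We obtain $M-pq$ with all its pieces intact, which suffices for both parities.

\emph{Case 2: $x$ and $y$ are the two copies of a vertex $w$ of $M$.} Assign each piece at $w$ to a copy at which it has an edge, so that both copies are used. Delete its edges to the other copy. If $j$ is odd, contract the half at $w$ of each such piece into the assigned copy. This gives a gadget of the second kind, with an intact half on each edge. If $j$ is even, contract each of the two pieces at $w$ into its copy. At least three intact pieces remain in series.

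\emph{Case 3: $x$ and $y$ are vertices of $W$ that lie in no common piece.} If $j$ is even, at least three pieces have neither $x$ nor $y$ as an inner vertex. Two of them lie on the same arc of the cycle between $x$ and $y$, as required.

Suppose that $j$ is odd. If $x\in V(M)$, put $p=x$. Otherwise choose a half containing $x$, and let $p$ be the vertex of $M$ in it. Define $q$ from $y$ in the same way. If $p\neq q$, contract the chosen halves. If $p=q$, then $x$ and $y$ are inner vertices of different pieces at $p$. Contract the half containing $x$, and contract all of the piece containing $y$, except $p$, into its other terminal. In both cases $x$ and $y$ become distinct vertices of $M$, and every edge of $M$ that does not join them retains an intact half.
\qed
\end{proof}

\section{Coarsening a Graph at a Single Scale}

We next contract a graph to scale $\Delta$, while reserving for each remaining edge a region that witnesses its rank at a smaller scale $\rho$.

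\begin{lemma}[Computing a coarsening]\label{lem:coarse}
Let $G$ be a connected $K_h$-minor-free graph on $n\geq2$ vertices, and let $0<\rho\leq\Delta/10$. In expected polynomial time we can sample a map $c:V(G)\to V(G)$ and a set of \emph{regular} edges of $G$ with the following properties. Let $H$ be the graph on $c(V(G))$ in which every regular edge $uv$ with $c(u)\neq c(v)$ \emph{induces} the edge $c(u)c(v)$, of length $d_G(c(u),c(v))$.
\begin{description}
\item{(i)} $H$ is a minor of $G$, its edges have length at least $\Delta$, and $d_G(v,c(v))=O(\Delta)$ for all $v$.
\item{(ii)} Let $uv$ be an edge of length $\ell$. The probability that $c(u)\neq c(v)$ and $uv$ is regular is $O(\ell/\Delta)$. The probability that $c(u)\neq c(v)$ and $uv$ is not regular is $O(\ell\rho\log^2n/\Delta^2)$. If $\ell\leq\Delta/n$, then $c(u)=c(v)$.
\item{(iii)} Suppose that $H[U]$ contains a model of some $M\in\M$, and choose for each model edge a regular edge that induces it. Then some chosen edge $e$ satisfies
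\[
\rank\bigl(e,\operatorname{diam}_G(U)+O(\Delta)\bigr)>\rank(e,\rho).
\]
\end{description}
\end{lemma}
\begin{proof}
Let $d$ be the distance obtained by giving length zero to all edges of length at most $\Delta/n$. Then $d\leq d_G\leq d+\Delta$. Unless stated otherwise, distances in this proof refer to $d$.

Let $N$ be a maximal set of vertices at pairwise distance at least $\Delta$. Take a sparse cover for radius $3\Delta$, and let the \emph{type} of $x\in N$ be a set of the cover containing the ball of radius $3\Delta$ around $x$. Points of the same type are at distance $O(\Delta)$, and at most $\tau$ types occur within distance $3\Delta$ of any vertex.

Give each type an independent shift, uniform in $[0,\Delta/4]$. Give each $x\in N$ an independent exponential shift of mean $\sigma=\Delta/(4\ln 2n)$. We condition on all exponential shifts being at most $\Delta/4$, an event of probability at least $1/2$. The \emph{score} of $x\in N$ at a vertex $v$ is the shift of $x$, plus the shift of its type, minus $d(v,x)$. Almost surely there are no ties. The point of highest score is the \emph{winner} at $v$, and the points whose scores are within $4\rho$ of the highest are the \emph{contenders}. Every contender is within distance $2\Delta$ of $v$.

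The \emph{core} of $x$ is the set of vertices whose only contender is $x$. The \emph{corridor} of $\{x,y\}$ is the set of vertices whose contenders are exactly $x$ and $y$. All these sets are disjoint, and $x$ lies in its own core. As we move along a shortest path towards $x$, the lead of $x$ over any other point cannot decrease. Hence cores are connected. For the same reason, if $x$ wins at a vertex of the corridor of $\{x,y\}$, then a shortest path from there to $x$ stays within this corridor and the core of $x$, and $x$ wins along all of it.

An edge $uv$ with winners $x\neq y$ is \emph{regular} if, at both $u$ and $v$, every point other than $x,y$ scores more than $8\rho$ below the winner. We then say that $x$ and $y$ are \emph{neighbors}. By the previous paragraph, their cores are joined by a path through $uv$ whose inner vertices lie in their corridor. Consider the graph on $N$ that joins neighbors of the same type, and pick a representative of each component. Let $c(v)$ be the representative of the winner at $v$. Property (i) follows.

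We now prove (ii). If $\ell\leq\Delta/n$, then $u$ and $v$ have the same winner. If $uv$ is regular and $c(u)\neq c(v)$, then the two winners have different types, and the best scores of these types at $u$ differ by at most $2\ell$. We may assume that $\ell\leq\Delta$, so that both types occur within distance $3\Delta$ of $u$. For each of the at most $\tau^2$ pairs of types, the uniform shifts make this event have probability $O(\ell/\Delta)$.

Suppose that the winners differ and $uv$ is not regular. Put $a=\min\{2\ell,8\rho\}$ and $b=\max\{2\ell,8\rho\}$. Then at $u$ or at $v$, the second score is within $a$ of the first, and the third is within $b$ of the first. We bound the probability of this at a fixed vertex, and drop the conditioning at the cost of a factor $2$. Fix the uniform shifts and a pair of points. Reveal all other scores, and let $m$ be their maximum. Given that both scores of the pair exceed $m$, they are independent and, by memorylessness, have densities at most $1/\sigma$. So they are at most $m+b$, and within $a$ of each other, with probability at most $2ab/\sigma^2$. Exactly one pair holds the top two scores. The total probability is therefore $O(ab/\sigma^2)$, as claimed.

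For (iii), let $j$ be the least value of $\rank(f,\rho)$ over the chosen edges $f$, attained at $e$. Let $f=uv$ be a chosen edge with winners $x,y$. If $j=0$, let $Z_f$ be the edge $f$. Otherwise, let $Z_f$ be the block defining $\rank(f,\rho)$. In that case $d(u,v)\leq\rho$. At any vertex within distance $\rho$ of $u$, the scores of $x$ and $y$ then differ by at most $4\rho$, and all other scores are more than $6\rho$ below that of $x$. So $Z_f$ lies in the corridor of $\{x,y\}$.

Take shortest paths from $u$ to $x$ and from $v$ to $y$. They are disjoint, since their vertices have different winners. Let $p$ and $q$ be their last vertices in $Z_f$. Then $(Z_f,p,q)$ has a rooted minor in $\A_j$, and the remaining parts of the two paths join its terminals to the two cores.

Expand each branch set of the model of $M$ into the cores of the points it represents, connected through corridors. Different chosen edges use different corridors, and none of these is used inside a branch set. We obtain a model in $G$ of a graph $W$ as in Lemma~\ref{lem:growth}. It lies within $d_G$-distance $\operatorname{diam}_G(U)+O(\Delta)$ of both ends of $e$. In the subgraph induced by all vertices within this distance, the model edges therefore lie in a block of rank at least $j+1$. This block contains an edge of $Z_e$, and hence contains $e$.
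\qed
\end{proof}

\section{Embedding a Colored Graph into Its Red Minors}

Suppose that every edge of a graph is colored red or blue. A \emph{red minor} is a minor that has a model in which all model edges are red. Fix $h$, take $\tau$ from Theorem~\ref{thm:tools}, and put
\[
A=32\tau,\qquad \beta=60\tau A,\qquad r_i=\beta^i.
\]
The goal of this section is the following lemma.

\begin{lemma}[Removing the blue edges]\label{lem:color}
Let $H$ be a colored $K_h$-minor-free graph with edge lengths at least $1$, and let $L\geq1$ be an integer. In expected time polynomial in $|V(H)|$ and $L$, we can sample a host $Y$ for $H$, possibly disconnected, each of whose blocks is a single edge or a red minor of $H$. For every edge $e=uv$,
\[
\E\min\{d_Y(u,v),\beta^L\}=
\begin{cases}
O(\ell(e)) & \text{if $e$ is red,}\\
O(L^2\,\ell(e)) & \text{if $e$ is blue.}
\end{cases}
\]
\end{lemma}

For $i=1,\dots,L$, sample a partition of $V(H)$ from Theorem~\ref{thm:tools}(ii) with $\Delta=r_i$. The \emph{level} of a blue edge $e$ is $i+1$, where $i$ is the largest index whose partition separates its ends, or $i=0$ if there is none. Then
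\begin{equation}\label{eq:level}
\E\, r_{\mathrm{level}(e)}\leq r_1+\sum_{i=1}^L r_{i+1}\frac{\tau\ell(e)}{r_i}=O(L\,\ell(e)).
\end{equation}

We construct successively coarser partitions of $V(H)$ into \emph{$i$-groups}, for $i=0,\dots,L$, starting with singletons. Every $i$-group will be connected by blue edges of level at most $i$, and so will have diameter at most $r_i$. Each group has a root, and $\pi_i(v)$ denotes the root of the $i$-group of $v$. Let $\delta_i(v)$ be the sum of $r_k$ over all $1\leq k\leq i$ with $\pi_k(v)\neq\pi_{k-1}(v)$. Thus $d_H(v,\pi_i(v))\leq\delta_i(v)\leq2r_i$.

Let $P_i$ be the graph on the roots of the $i$-groups in which every red edge $uv$ with $\pi_i(u)\neq\pi_i(v)$ gives an edge $\pi_i(u)\pi_i(v)$ of length $\ell(uv)+\delta_i(u)+\delta_i(v)$. Among parallel edges we keep a shortest one. Then $P_i$ is a red minor of $H$, and it does not shrink the distances between roots. We write $p_i(x,y)$ for the distance in $P_i$ between $\pi_i(x)$ and $\pi_i(y)$, which may be infinite.

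To pass from $i-1$ to $i$, put $R_i=100\tau Lr_i$, and call two vertices of $P_{i-1}$ \emph{close} if their distance in $P_{i-1}$ is at most $4R_i$. We maintain a partition of $V(P_{i-1})$ into \emph{teams}, initially singletons, such that:
\begin{description}
\item{(a)} no two members of a team are close;
\item{(b)} between any two different teams there is at most one close pair.
\end{description}
Consider the blue edges $uv$ of level $i$ one at a time, and merge the teams of $\pi_{i-1}(u)$ and $\pi_{i-1}(v)$ unless this would violate (a) or (b). Each final team gives an $i$-group, the union of the groups of its members. The next lemma chooses its root.

\begin{lemma}[Choosing the roots]\label{lem:roots}
We can choose in polynomial time one member of each team as its root, so that the set $S_i$ of all other members satisfies the following. Every set of diameter at most $R_i$ in $P_{i-1}$ contains at most $\tau$ points of $S_i$.
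\end{lemma}
\begin{proof}
We add points to $S_i$ one at a time. Let $U$ consist of the members not yet in $S_i$, taken from the teams that still have at least two such members. We claim that if $U\neq\emptyset$, then some $z\in U$ has at most $\tau$ points of $U$ within distance $R_i$.

Take a maximal subset of $U$ with pairwise distances greater than $2R_i$. Assign every vertex of $P_{i-1}$ within distance $2R_i$ of this subset to its nearest point, breaking ties by a fixed order. The resulting \emph{cells} are connected in $P_{i-1}$, and they cover $U$. Each contains the ball of radius $R_i$ around its center. Any two vertices of a cell are close, so by (a) a team meets a cell at most once.

Every team is spanned by the tree of blue edges that merged it. In each team that meets $U$, contract the members outside all cells, along this tree, into members inside cells. Then contract the cells. This gives a simple minor of $H$ whose vertices are the cells. The team of any $u\in U$ meets at least two cells, so it joins the cell of $u$ to another cell that it meets. By (a) and (b), different points of $U$ in one cell lead to different neighboring cells. By Theorem~\ref{thm:tools}(i), some cell therefore contains at most $\tau$ points of $U$. Its center is the required $z$.

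Add $z$ to $S_i$, and repeat until every team has one member left. Given a set of diameter at most $R_i$, consider the moment when the first of its points was added. All of its points that end up in $S_i$ were in $U$ at that moment, so there are at most $\tau$ of them.
\qed
\end{proof}

We call the points of $S_i$ the \emph{sites} of level $i$. Join every such site $z$ to $\pi_i(z)$ by a new edge of length $Ar_i$, called a \emph{link} of level $i$. Let $\Gamma_i$ be the graph on $V(H)$ formed by the red edges and the links of level at most $i$, and put $\Gamma=\Gamma_L$. Following links, we get
\begin{equation}\label{eq:links}
d_{\Gamma_i}(v,\pi_i(v))\leq A\delta_i(v)\leq2Ar_i
\qquad\text{and}\qquad
d_{\Gamma_i}(\pi_i(x),\pi_i(y))\leq A\,p_i(x,y).
\end{equation}

Let $uv$ be a blue edge of level $i\leq L$. If its ends lie in different $i$-groups, then their teams were not merged when $uv$ was considered. So either there was a close pair between these teams, or a third team had a close pair with each of them. In all cases \eqref{eq:links} gives
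\begin{equation}\label{eq:detour}
d_\Gamma(u,v)\leq12Ar_i+8AR_i=O(Lr_i).
\end{equation}

It remains to embed $\Gamma$ with constant expected stretch. We will cut out a neighborhood of every site. An edge may be near sites of many levels, so we keep track of how much of its length is still available for cutting. Define weights $\omega_i$ on the edges of $\Gamma_i$, and write $\omega_i(x,y)$ for the resulting distance in $\Gamma_i$. Let $\omega_0=\ell$. For $i\geq1$, put
\[
g_i(v)=\min\{2r_i,\max\{r_i,\omega_{i-1}(v,S_i)\}\}.
\]
Links of level $i$ get weight $Ar_i$, and every edge $e=uv$ of $\Gamma_{i-1}$ gets weight
\begin{equation}\label{eq:budget}
\omega_i(e)=\omega_{i-1}(e)-|g_i(u)-g_i(v)|\geq0.
\end{equation}

\begin{lemma}[Enough length remains]\label{lem:remain}
For all $0\leq i\leq L$ and all $x,y\in V(H)$,
\[
p_i(x,y)\leq(1+1/L)^i\,\omega_i(x,y)+Ar_i\leq3\,\omega_i(x,y)+Ar_i.
\]
Moreover, for $i\geq1$, any subset of $S_i$ with pairwise $\omega_{i-1}$-distances at most $33\tau Lr_i$ has at most $\tau$ points.
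\end{lemma}
\begin{proof}
We use induction on $i$. For $i=0$ we have $p_0=\omega_0$. Let $i\geq1$ and $r=r_i$. By induction, a set as in the second assertion has diameter at most $99\tau Lr+Ar_{i-1}\leq R_i$ in $P_{i-1}$. So that assertion follows from Lemma~\ref{lem:roots}.

Call the open $\omega_{i-1}$-ball of radius $2r$ around a point of $S_i$ its \emph{zone}. In \eqref{eq:budget} an edge loses at most $r$, and it loses nothing unless one of its ends lies in a zone.

Consider a path in $\Gamma_{i-1}$ of $\omega_i$-weight $s\leq21\tau Lr$. Follow it until it first meets a zone. Go through the site of this zone directly to the last vertex of the path in the zone. Then do the same with the next vertex of the path that lies in a zone, and so on. The sites visited are distinct. Measured in $\omega_{i-1}$, each visit costs at most $4r$, and at most $2r$ more for the losses on the two adjacent edges. If there were $\tau+1$ visits, then the first $\tau+1$ sites would be at pairwise distance at most $s+6\tau r\leq33\tau Lr$, which is impossible. So the ends of the path are at $\omega_{i-1}$-distance at most $s+6\tau r$.

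Now take any path in $\Gamma_{i-1}$, from $x$ to $y$, of $\omega_i$-weight $s$. Split it greedily into at most $s/(21\tau Lr)+1$ subpaths of weight at most $21\tau Lr$, separated by single edges. We get
\[
\omega_{i-1}(x,y)\leq s+7\tau r\Bigl(\frac{s}{21\tau Lr}+1\Bigr)=\Bigl(1+\frac1{3L}\Bigr)s+7\tau r.
\]
By induction, $q=p_{i-1}(x,y)$ is at most $(1+1/L)^{i-1}(1+1/(3L))s+22\tau r$. By Lemma~\ref{lem:roots}, a path of length $q$ in $P_{i-1}$ contains at most $\tau(q/R_i+1)$ points of $S_i$. Each of them adds at most $2r$ to the length of its image in $P_i$. Therefore
\begin{equation}\label{eq:segment}
p_i(x,y)\leq\Bigl(1+\frac1{3L}\Bigr)q+2\tau r\leq(1+1/L)^is+Ar.
\end{equation}

Finally, consider an $\omega_i$-shortest path in $\Gamma_i$ that uses $m$ links of level $i$. Apply \eqref{eq:segment} to the $m+1$ segments that remain when these links are removed. The two ends of such a link have the same root, and the weight $Ar$ of each link pays for one additive term. A single term $Ar$ remains.
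\qed
\end{proof}

We can now build the host.

\begin{proof}[of Lemma~\ref{lem:color}]
Call two sites of level $i$ equivalent if they are connected by a sequence of such sites with consecutive $\omega_{i-1}$-distances at most $5r_i$. A class with more than $\tau$ sites would contain $\tau+1$ sites at pairwise distance at most $5\tau r_i$. So by Lemma~\ref{lem:remain}, every class has at most $\tau$ sites. Choose one of them as its \emph{center}.

Pick $\theta_i$ uniformly in $(r_i,2r_i)$. The \emph{hole} of a class of level $i$ is the set of vertices at $\omega_{i-1}$-distance less than $\theta_i$ from the class. Holes of the same level are disjoint, and each lies within $\omega_{i-1}$-distance $5\tau r_i$ of its center. We need two observations.
\begin{description}
\item{(H1)} If $\pi_i(v)\neq\pi_{i-1}(v)$, then $v$ lies in a hole of level $i$.
\item{(H2)} Let $k\leq j$, and suppose that $v$ lies in no hole of level $k+1,\dots,j$. If $p_k(v,y)\leq50\tau r_k$, then $p_j(v,y)\leq p_k(v,y)$ and $\delta_j(y)=\delta_k(y)$.
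\end{description}
For (H1), the vertex $\pi_{i-1}(v)$ is a site, and by \eqref{eq:links} it is within distance $2Ar_{i-1}<\theta_i$ of $v$. For (H2), take a shortest path in $P_k$ from $\pi_k(v)$ to $\pi_k(y)$. By \eqref{eq:links}, each of its vertices is within distance $52\tau Ar_k\leq r_{k+1}$ of $v$ in $\Gamma_k$. So none of them is a site of level $k+1,\dots,j$, and the path survives in $P_j$ with no increase in length.

The \emph{address} of $v$ is the list of the holes containing it, in decreasing order of level. For every prefix of an address we create one graph. For the empty prefix it is a copy of $P_L$, and for a prefix ending with a hole of level $k$ it is a copy of $P_{k-1}$. In the latter case, let $z$ be the center of this hole, and suppose that the preceding prefix has a copy of $P_j$. Join $z$ in the new copy to $\pi_j(z)$ in the preceding copy, by a bridge of length $\delta_j(z)$. This defines $Y$. The image of $v$ is the vertex $\pi_j(v)$ in the copy of $P_j$ created for its full address. By (H1), this vertex is labeled $v$. Hence $Y$ is a host, and its blocks are as required.

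\begin{description}
\item{(H3)} Consider the copy of $P_j$ for some prefix of the address of $v$, and suppose that all remaining holes in the address have level at most $i$. Then the image of $v$ is within distance $O(r_i)$ of the vertex $\pi_j(v)$ of this copy.
\end{description}
If no hole remains, the distance is zero. Otherwise, let the next hole have level $k$ and center $z$. By Lemma~\ref{lem:remain}, both $p_{k-1}(v,z)$ and $p_k(v,z)$ are at most $47\tau r_k$. By (H2), we have $p_j(v,z)\leq47\tau r_k$, and the bridge has length at most $2r_k$. So we reach $\pi_{k-1}(v)$ in the next copy at cost $O(r_k)$. Summing over the remaining holes proves (H3).

Let $e=uv$ be an edge of $\Gamma$, of length $\ell\geq1$. Let $i$ be the highest level of a hole containing exactly one of $u,v$, or $i=0$ if there is none. We claim that
\begin{equation}\label{eq:edge}
d_Y(u,v)=O(\ell+r_i).
\end{equation}
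The longest common prefix of the two addresses has a copy of some $P_j$ with $j\geq i$, and neither vertex lies in a hole of level $i+1,\dots,j$. By (H3) it suffices to bound $p_j(u,v)$. Let $k$ be the least index in $\{i,\dots,L\}$ with $r_k\geq\ell$, or $k=L$ if there is none. Then $r_k=O(\ell+r_i)$, and $e$ is an edge of $\Gamma_k$. So $p_k(u,v)\leq3\ell+Ar_k$, which settles the case $j=k$. If $j>k$, then $\ell\leq r_k$, and (H2) applies. If $j<k$, then $u$ and $v$ share a hole of level $j+1\leq k$, and Lemma~\ref{lem:remain} gives $p_j(u,v)=O(r_k)$. This proves \eqref{eq:edge}.

Consider any level $m$ with $r_m>\ell$. Then $e$ is an edge of $\Gamma_{m-1}$. Its ends cannot lie in two different holes of level $m$, since their nearest sites would be at distance at most $5r_m$. So a hole of level $m$ separates them with probability $|g_m(u)-g_m(v)|/r_m$. Since \eqref{eq:budget} telescopes,
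\[
\E\, r_i\leq\ell+\sum_{m:\,r_m>\ell}|g_m(u)-g_m(v)|\leq2\ell.
\]
Thus, given $\Gamma$, we have $\E\,d_Y(x,y)=O(d_\Gamma(x,y))$ for all $x,y$. This is the bound for red edges. The bound for blue edges follows from \eqref{eq:detour} and \eqref{eq:level}, where for an edge of level $L+1$ we use the truncation at $r_L$.
\qed
\end{proof}

\section{Lower Bounds}

One argument gives both of our lower bounds. A \emph{graded gadget} is a gadget with heights in $[0,1]$ on its vertices, where $s$ has height $0$ and $t$ has height $1$. It may have one \emph{flat} edge, whose ends have equal heights. Every vertex, and every other edge, must lie on an $s$--$t$ path along which the height strictly increases. \emph{Partial powers} are defined like powers, except that the flat edge is never replaced. Every gadget can be graded with no flat edge, by an $st$-numbering \cite{LEC67}.

\begin{lemma}[Lower bounds for partial powers]\label{lem:lower}
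Let $\CC$ be a target, and let $J\notin\CC$ be a graded gadget. Any $k$-th partial power $G$ of $J$ has edge lengths for which every stochastic embedding into $\CC$ has distortion $\Omega(\sqrt k)$. If $J$ has no flat edge, the bound is $\Omega(k)$. The constants depend only on $J$.
\end{lemma}
\begin{proof}
Let $4\eta$ be the least height difference along an edge of $J$ that is not flat. Put $\varepsilon=\eta/\sqrt k$ if there is a flat edge, and $\varepsilon=\eta$ otherwise.

Call the partial powers that occur in the construction of $G$ \emph{copies}. The copy $G$ has \emph{size} $1$. In a copy of size $\lambda$, the \emph{child} that replaces an edge with height difference $\xi$ has size $\xi\lambda$, and the flat edge has length $\varepsilon\lambda$. A copy that is a single edge has length equal to its size. Since $s$ and $t$ are not adjacent, we always have $\xi\leq1-4\eta$. Rescaling the heights inside each copy, and reversing them where necessary, gives a $1$-Lipschitz height function on $G$. The length of a monotone path is the height difference of its ends.

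Fix a non-contracting map of $G$ into some $Y\in\CC$, and let $d_Y(e)$ be the distance between the images of the ends of $e$. Let $Q$ be a copy of size $\lambda$ that is not a single edge. Call an edge $e$ of $Q$ \emph{long for $Q$} if $d_Y(e)\geq\varepsilon\lambda/2$. Call $Q$ \emph{tight} if $J$ has no flat edge, or if the flat edge $ab$ of $Q$ itself has $d_Y(ab)<\eta\lambda/2$. We claim that a tight copy has a child in which every monotone path between the terminals contains an edge long for $Q$.

Suppose not, and choose in each child a monotone path with no such edge. Its edges have length less than $\eta\lambda/2$. Its \emph{middle} consists of the vertices whose heights differ by at least $\eta\lambda$ from those of both ends. For $w\in V(J)$, let $B_w$ be the union of the subpaths that lead from $w$ to the adjacent middles. Heights in $B_w$ are within $3\eta\lambda/2$ of the height of $w$.

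A middle is at distance at least $\eta\lambda$ from every vertex that is not an inner vertex of its child. A path between two different sets $B_w$ must use the flat edge of $Q$, or cross a height interval of length at least $\eta\lambda$ inside a child, or run outside $Q$ from one terminal to the other. So the middles and the sets $B_w$ are at pairwise distance at least $\varepsilon\lambda$, except that each middle meets the two sets at its ends. If there is a flat edge $ab$, then all of them other than $B_a$ and $B_b$ are at distance at least $\eta\lambda$ from $a$.

Map every edge of the chosen paths, and the flat edge, to a shortest path in $Y$. Each vertex in the image of an edge of a chosen path is at distance less than $\varepsilon\lambda/4$ from the image of one of its ends. By non-contraction, the images of the sets $B_w$ are disjoint. For the same reason, the images of the middles and of the flat edge are disjoint from each other, and each meets only the images of the two sets at its ends. Hence $J$ is a minor of $Y$. This contradiction proves the claim.

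Now take a stochastic embedding with distortion $D$. If there is a flat edge, we may assume that $D\leq\sqrt k/4$. By Markov's inequality, every copy is then tight with probability at least $1/2$.

Fix a distribution on the monotone $s$--$t$ paths of $J$ that uses every edge other than the flat one with probability at least $\mu>0$. Applying it recursively, independently of the embedding, gives a random path $\gamma$ of length $1$ in $G$. Given that $\gamma$ traverses a copy $Q$, it contains an edge long for $Q$ with probability at least $\mu/2$. At each of the $k$ depths, the sizes of the traversed copies sum to $1$. On the other hand, the sizes of the copies for which a fixed edge $e$ is long decrease geometrically, so their sum is $O(d_Y(e)/\varepsilon)$. Therefore
\[
\frac{\mu k}{2}\leq O(1/\varepsilon)\cdot\E\sum_{e\in\gamma}d_Y(e)\leq O(D/\varepsilon),
\]
which gives both bounds.
\qed
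\end{proof}

\section{Putting Everything Together}\label{sec:together}

\begin{lemma}[Computing the embedding]\label{lem:upper}
Let $\CC$ be a target satisfying \eqref{eq:star}, and let $\F$ be a minor-closed family in which no member of $\J$ is recurrent. Then $D_n(\F,\CC)=O(\log^{2/3}n)$, and the embedding can be sampled in expected polynomial time.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:ramsey}(i), $\F$ omits all $\J$-graphs of some depth. So ranks in $\F$ are bounded by a constant $k_0$, and can be computed by rooted minor tests. Also, $\F$ excludes $K_h$ for some $h\geq3$.

Let $G\in\F$ be connected, with $n\geq2$ vertices. Put $L=\lceil\log^{1/3}n\rceil+L_0$, for a sufficiently large constant $L_0$, and let $\Lambda=\beta^L$ and $\Delta_i=\Lambda^i$. Choose $i_1$ with $\Delta_{i_1}\geq\operatorname{diam}(G)$. For $i_0\leq i<i_1$, apply Lemma~\ref{lem:coarse} to $G$ with $\Delta=\Delta_i$ and $\rho=\Delta_{i-2}$, obtaining $c_i$ and $H_i$. Here $\Delta_{i_0}$ is a sufficiently small fraction of the shortest edge length, so that $c_{i_0}$ is injective. An \emph{$i$-cluster} is a maximal set on which $c_i,\dots,c_{i_1-1}$ are all constant. It has diameter $O(\Delta_i)$. The $i_0$-clusters are singletons, and the only $i_1$-cluster is $V(G)$.

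Call an edge $e$ \emph{stable at $i$} if $\rank(e,\Delta_{i-2})=\rank(e,\Delta_{i+2})$. Every edge is stable at all but at most $4k_0$ indices.

For an $(i+1)$-cluster $Q$, let $H_Q$ be the subgraph of $H_i$ on $c_i(Q)$ whose edges are those induced by regular edges of $G[Q]$. Color an edge red if at least one of these inducing edges is stable at $i$, and blue otherwise. Then every red minor of $H_Q$ belongs to $\CC$. Indeed, otherwise some $M\in\M$ has a model whose model edges are all induced by stable edges. The diameter of $c_i(Q)$ is $O(\Delta_{i+1})$. So, for large $L_0$, Lemma~\ref{lem:coarse}(iii) gives $\rank(e,\Delta_{i+2})>\rank(e,\Delta_{i-2})$ for one of these edges, a contradiction.

Apply Lemma~\ref{lem:color} to $H_Q$, with $\Delta_i$ as the unit of length. The resulting host $Y_Q$ belongs to $\CC$ and is $K_h$-minor-free. Partition it by Theorem~\ref{thm:tools}(ii), with $\Delta=\Delta_{i+1}$. For every part take a separate copy of $Y_Q$, and join one vertex of that part, in that copy, to a new common root. The root is labeled by a vertex of $Q$, and each new edge has length $O(\Delta_{i+1})$, at least the distance between its labels. Represent each vertex of $H_Q$ in the copy for its own part. In the resulting graph $T_Q$, every vertex of $H_Q$ is within distance $O(\Delta_{i+1})$ of the root. Moreover, given $Y_Q$,
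\[
\E\, d_{T_Q}(x,y)=O\bigl(\min\{d_{Y_Q}(x,y),\Delta_{i+1}\}\bigr).
\]

For an $i_0$-cluster $Q=\{v\}$, let $T_Q$ be a single vertex, the image of $v$. Whenever an $i$-cluster $Q'$ is contained in an $(i+1)$-cluster $Q$, join the root of $T_{Q'}$ to the vertex $c_i(Q')$ of $T_Q$. This bridge has length $O(\Delta_i)$, again at least the distance between its labels. We obtain a host for $G$ whose blocks all belong to $\CC$.

Let $uv$ be an edge of length $\ell$, and let $i$ be the largest index with $c_i(u)\neq c_i(v)$. Then $u$ and $v$ lie in a common $(i+1)$-cluster $Q$. Summing a geometric series, their distance in the host is at most
\[
O(\Delta_i)+d_{T_Q}(c_i(u),c_i(v))=O(\Delta_{i+1}).
\]
Indices with $\Delta_{i+1}\leq\ell$ thus contribute $O(\ell)$ to the expected distance in total. Indices with $\Delta_i\geq n\ell$ do not occur. This leaves $O(1+\log n/L)$ indices, and we bound the contribution of each by Lemma~\ref{lem:coarse}(ii).

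The event that $uv$ is not regular contributes
\[
O(\Delta_{i+1})\cdot O\bigl(\ell\Delta_{i-2}\log^2n/\Delta_i^2\bigr)=O(\ell\log^2n/\Lambda)=O(\ell).
\]
The event that $uv$ is regular and $c_i(u)\neq c_i(v)$ has probability $O(\min\{1,\ell/\Delta_i\})$. In that case $uv$ induces an edge of $H_Q$ of length $\ell+O(\Delta_i)$, which is red if $uv$ is stable at $i$. By Lemma~\ref{lem:color}, this contributes $O(\ell)$ if $uv$ is stable at $i$, and $O(L^2\ell)$ otherwise. The distortion is therefore $O(1+\log n/L+k_0L^2)=O(\log^{2/3}n)$.

The number of indices is polynomial in the size of the input, and every step takes expected polynomial time.
\qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:general}]
A target contains all trees, so $D_n(\F,\CC)=O(\log n)$ by \cite{FRT04}. A $k$-th power of a gadget has $2^{O(k)}$ vertices. Hence, if a gadget outside $\CC$ is recurrent, Lemma~\ref{lem:lower} gives $D_n(\F,\CC)=\Omega(\log n)$.

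Suppose that no gadget outside $\CC$ is recurrent. Let $\CC^+$ consist of the graphs in which every block belongs to $\CC$, or is a cycle, or has no cycle of length greater than $4$. This is a target that contains $\CC$ and satisfies \eqref{eq:star}. By Lemmas~\ref{lem:ramsey}(ii) and~\ref{lem:upper}, we can embed into $\CC^+$ with distortion $O(\log^{2/3}n)$. In each block of the host that is a cycle, delete one edge, chosen with probability proportional to its length. In each other block with no cycle of length greater than $4$, keep only a minimum spanning tree. The expected stretch of an edge is at most $2$ in the first case, and at most $3$ in the second. The resulting graph belongs to $\CC$.
\qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:planar}]
Here $\M=\{K_5,K_{3,3}\}$, and the members of $\J$ of the first kind are exactly the Kuratowski gadgets. If one of them is recurrent, we apply Lemma~\ref{lem:ramsey}(ii) and Theorem~\ref{thm:general}.

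For the converse, we check that every member of $\J$ of the second kind has a Kuratowski gadget as a rooted minor. If a terminal has a single edge, contracting this edge gives $K_5$ or $K_{3,3}$ minus an edge. The only other possibility is a $K_4$ on $a,b,c,d$, with $s$ adjacent to $a,b$ and $t$ adjacent to $c,d$. Deleting $ab$ and $cd$ then gives $K_{3,3}$ minus the edge $st$. So if no Kuratowski gadget is recurrent, then no member of $\J$ is, and Lemma~\ref{lem:upper} applies.
\qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:middle}]
The second power of the first Kuratowski gadget has a $K_5$ minor. The third power of either of the others contains a subdivision of $K_{3,3}$ in which every edge is subdivided. So no Kuratowski gadget is recurrent in $\F^*$, and the upper bound follows from Theorem~\ref{thm:planar}.

For the lower bound, take $K_{3,3}$ with sides $\{s,x,b\}$ and $\{t,y,a\}$, and let $J$ be obtained by subdividing $st$ with a vertex $z$. Give $y$ height $1/4$, give $a,b,z$ height $1/2$, and give $x$ height $3/4$. The paths $saxt$, $sybt$, $syxt$ and $szt$ show that $J$ is a graded gadget with flat edge $ab$. It is not planar. By Lemma~\ref{lem:lower}, it suffices to show that every partial power $G$ of $J$ belongs to $\F^*$.

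The graph $J+st$ has $7$ vertices and $11$ edges, so it has no $K_5$ minor. Neither does $G$, which is a subgraph of a $2$-sum of copies of $J+st$.

The second excluded graph has maximum degree $3$, so it is a minor only if it occurs as a subdivision. It is therefore enough to show that every subdivision of $K_{3,3}$ in $G+st$ contains a flat edge joining two of its branch vertices. We use induction on the depth. Suppose that a child contains a branch vertex as an inner vertex. Since $K_{3,3}$ is $3$-connected, the child contains all branch vertices, and the part of the subdivision outside it is at most one path between its terminals. We replace this path by an edge, and apply induction. Otherwise, every child is used at most as a path between its terminals, and we obtain a subdivision of $K_{3,3}$ in $J+st$. This graph has only six vertices of degree at least $3$, and $a$ and $b$ both have degree exactly $3$. Hence both are branch vertices, and the edge $ab$ is used.
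\qed
\end{proof}

\end{document}
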